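\documentclass[a4paper,11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[english]{babel}
\usepackage{amsmath,amsfonts,amssymb,amsthm,bm}
\usepackage[a4paper]{geometry}
\usepackage{hyperref}
\newtheorem{te}{Theorem}[section]
\newtheorem{prop}[te]{Proposition}
\newtheorem{co}[te]{Corollary}
\newtheorem{qu}[te]{Question}
\newtheorem{lemme}[te]{Lemma}
\theoremstyle{definition}
\newtheorem{de}[te]{Definition}
\theoremstyle{remark}
\newtheorem{rque}[te]{Remark}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\rk}{\mathrm{rk}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\abs}[1]{\lvert#1\rvert}
\title[Formal solutions and uniform instability]{Formal solutions and uniform instability of acylindrically hyperbolic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
We prove that no acylindrically hyperbolic group is uniformly flexibly stable in permutations. This solves a problem that Becker and Chapman posed for non-elementary hyperbolic groups. More precisely, for every $n\geq 2$, such a group admits a map to $\Sym(n)$ that is multiplicative up to an error affecting at most $12$ points, and that lies at the largest possible distance from every action on a finite set. We obtain analogous results for the rank metric over any field, and for every family of compact groups with respect to which some free group is unstable. These results are deduced from a uniform version of Merzlyakov's theorem, in which formal solutions are read off by maps defined on the whole group.
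\end{abstract}

\maketitle

\section{Introduction}

If a group almost acts on a finite set, must there be a true action nearby? Questions of this type go back to Ulam, and were first studied for unitary representations and the operator norm. In that setting Kazhdan \cite{Kaz82} gave a positive answer for amenable groups. The answer is negative as soon as the group has a quasimorphism that is not at bounded distance from a homomorphism (see \cite{BOT13,GLMR23}). By a theorem of Epstein and Fujiwara \cite{EF97}, this covers all non-elementary hyperbolic groups.

\smallskip

The question for permutations was taken up by Becker and Chapman in \cite{BC23}. Let us recall their definitions. For $\sigma\in\Sym(n)$ and $\tau\in\Sym(N)$ with $n\leq N$, the normalised Hamming distance is
\[d_H(\sigma,\tau)=\frac{\abs{\{i\leq n \ \vert \ \sigma(i)\neq\tau(i)\}}+N-n}{N}.\]
The \emph{defect} of a map $f:G\rightarrow\Sym(n)$, and its distance to a map $\psi:G\rightarrow\Sym(N)$, are
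\[\mathrm{def}(f)=\sup_{g,h\in G}d_H(f(gh),f(g)f(h))\qquad\text{and}\qquad d_\infty(f,\psi)=\sup_{g\in G}d_H(f(g),\psi(g)).\]
The group $G$ is \emph{uniformly flexibly stable} (in permutations) if for every $\varepsilon>0$ there is $\delta>0$ with the following property: for every $n$ and every $f:G\rightarrow\Sym(n)$ of defect at most $\delta$, some homomorphism $\psi:G\rightarrow\Sym(N)$ with $N\geq n$ satisfies $d_\infty(f,\psi)\leq\varepsilon$.

\smallskip

Becker and Chapman proved that amenable groups and the groups $\mathrm{SL}_k(\mathbb{Z})$, $k\geq 3$, are uniformly flexibly stable, and that groups mapping onto the free group $F_2$ are not \cite[Theorems 1.2--1.4]{BC23}. They then asked whether every non-elementary hyperbolic group fails to be uniformly flexibly stable \cite[Problem 1.5]{BC23}. The unitary argument does not apply here. It exponentiates a small multiple of a quasimorphism, and symmetric groups have no one-parameter subgroups. Nor can one count on quotients. No finite-index subgroup of a group with property (T) maps onto $F_2$, and a hyperbolic group need not even be residually finite \cite{OAI26}.

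\smallskip

We solve this problem for all \emph{acylindrically hyperbolic} groups, that is, groups with a non-elementary acylindrical action on a hyperbolic space \cite{Osi16}. This class contains the non-elementary hyperbolic and relatively hyperbolic groups, most mapping class groups of surfaces of finite type, and $\mathrm{Out}(F_k)$ for $k\geq 2$.

\begin{te}\label{th1}
No acylindrically hyperbolic group is uniformly flexibly stable. In particular, no non-elementary hyperbolic group is uniformly flexibly stable.
\end{te}

This follows from a sharper statement, whose constants do not depend on the group.

\begin{te}\label{th2}
Let $G$ be an acylindrically hyperbolic group and let $n\geq 2$. There exists a map $f:G\rightarrow\Sym(n)$ with the following two properties.
\begin{enumerate}
\item For all $g,h\in G$, the permutations $f(gh)$ and $f(g)f(h)$ differ on at most $12$ points.
\item The map $f$ sends every finite-index subgroup of $G$ onto $\Sym(n)$.
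\end{enumerate}
In particular, $\mathrm{def}(f)\leq 12/n$, and $d_\infty(f,\psi)=1$ for every homomorphism $\psi:G\rightarrow\Sym(N)$ with $N\geq n$.
\end{te}

\begin{rque}
Apart from the value $12$, this cannot be improved. Indeed, $d_\infty$ never exceeds $1$, and a map to $\Sym(n)$ that is not a homomorphism has defect at least $2/n$. The theorem also applies to groups that have no non-trivial action on a finite set, such as Higman's group, which is acylindrically hyperbolic by \cite{MO15}.
\end{rque}

Together with the theorem of Becker and Chapman on amenable groups, this determines the stable groups in several classical families.

\begin{co}\label{virtual}
If a finite-index subgroup of a group $\Gamma$ maps onto an acylindrically hyperbolic group, then $\Gamma$ is not uniformly flexibly stable. Consequently, a subgroup of a hyperbolic group, of the mapping class group of an orientable closed surface with finitely many punctures, or of the fundamental group of a compact $3$-manifold is uniformly flexibly stable if and only if it is amenable.
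\end{co}

\subsection*{Other targets}

Let $\mathcal{Q}$ be a family of groups equipped with bi-invariant metrics. The defect of a map $G\rightarrow Q\in\mathcal{Q}$ is defined as above. One says that $G$ is \emph{uniformly $\mathcal{Q}$-stable} if for every $\varepsilon>0$ there is $\delta>0$ such that every map $G\rightarrow Q\in\mathcal{Q}$ of defect at most $\delta$ is uniformly $\varepsilon$-close to a homomorphism $G\rightarrow Q$. Let $Q_\varepsilon$ be the subgroup of $Q$ generated by the closed ball of radius $\varepsilon$ around $1$. We call $\mathcal{Q}$ \emph{non-archimedean} if $\sup_{Q\in\mathcal{Q}}\mathrm{diam}(Q_\varepsilon)$ tends to $0$ with $\varepsilon$. The main examples are the ultrametric families studied by Fournier-Facio in \cite{FF21}. Among families of compact groups, the non-archimedean ones are the only exceptions to instability.

\begin{te}\label{compact}
Let $\mathcal{Q}$ be a family of compact groups with compatible bi-invariant metrics. If $\mathcal{Q}$ is non-archimedean, then every free group is uniformly $\mathcal{Q}$-stable. Otherwise, no acylindrically hyperbolic group is uniformly $\mathcal{Q}$-stable.
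\end{te}

The method also applies to the rank metric. In that setting, Bachner proved that groups mapping onto $F_2$ are not uniformly flexibly stable, over any field \cite[Theorem 1.3]{Bac24}. The next result extends this to acylindrically hyperbolic groups, again with the largest possible distance. For an $n\times n$ matrix $A$ and $N\geq n$, we denote by $\widehat{A}$ the $N\times N$ matrix obtained by padding $A$ with zeros.

\begin{te}\label{rank}
Let $G$ be an acylindrically hyperbolic group, let $\Bbbk$ be a field and let $n\geq 2$. There exists a map $f:G\rightarrow\GL_n(\Bbbk)$ with the following two properties.
\begin{enumerate}
\item For all $g,h\in G$, one has $\rk(f(gh)-f(g)f(h))\leq 6$.
\item For every homomorphism $\psi:G\rightarrow\GL_N(\Bbbk)$ with $N\geq n$, there is $g\in G$ such that $\psi(g)-\widehat{f(g)}$ is invertible.
\end{enumerate}
\end{te}

\subsection*{A uniform version of Merzlyakov's theorem}

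Our approach comes from the first-order theory of groups. Merzlyakov \cite{Mer66} showed that if a non-abelian free group satisfies a sentence $\forall\bm{x}\ \exists\bm{y}\ \Sigma(\bm{x},\bm{y})=1$, then the system $\Sigma$ has a \emph{formal solution}, that is, a solution $\bm{y}$ given by words in $\bm{x}$. Andr\'e and Fruchter \cite{AF22} extended this to acylindrically hyperbolic groups, allowing constants and inequations. Their idea is to evaluate the sentence on a \emph{test sequence}. This consists of small cancellation words of the form $a^{m+1}ba^{m+2}b\cdots a^{m+K}b$, taken in a hyperbolically embedded subgroup $F(a,b)\times E$ with $E$ finite. On such elements the ambient group behaves as though it retracted onto a free group. The formal solution is then extracted by a limiting argument, for one system at a time.

\smallskip

We show that, for equations, the extraction can be carried out by a single map defined on the whole group. This map records the long powers of $a$ that an element contains. Let $\FF$ be the free group on $t_1,t_2,\ldots$, and call the elements $t_j^{\pm 1}$ \emph{letters}.

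\begin{te}\label{main}
Let $G$ be an acylindrically hyperbolic group. There exist a free subgroup $F(a,b)\subset G$, an integer $\theta\geq 1$ and a map $r:G\rightarrow\FF$ with the following two properties.
\begin{enumerate}
\item For all $g,h\in G$, one has $r(g^{-1})=r(g)^{-1}$, and $r(gh)^{-1}r(g)r(h)$ is a product of at most six conjugates of letters.
\item If $m_1,\ldots,m_{s-1}$ are non-zero integers and $\abs{e_i}>\theta$ for all $i$, then
\[r(b^{m_0}a^{e_1}b^{m_1}\cdots a^{e_s}b^{m_s})=t_{\abs{e_1}-\theta}^{\mathrm{sgn}(e_1)}\cdots t_{\abs{e_s}-\theta}^{\mathrm{sgn}(e_s)}.\]
\end{enumerate}
\end{te}

The link with formal solutions is given by the following corollary. Taking $K>6\ell$ in it, one recovers the theorem of Andr\'e and Fruchter for equations without constants.

\begin{co}\label{merz}
Let $G$ be an acylindrically hyperbolic group, let $p,K\geq 1$, and let $F(\bm{z})$ be the free group on $\bm{z}=(z_1,\ldots,z_p)$. There exist a tuple $\bm{x}\in G^p$ and maps $r_1,\ldots,r_K:G\rightarrow F(\bm{z})$ such that:
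\begin{enumerate}
\item $r_k(w(\bm{x}))=w(\bm{z})$ for every word $w$ and every $k$;
\item for all $g,h\in G$, one has $r_k(gh)=r_k(g)r_k(h)$ for all but at most six values of $k$;
\item if $\Sigma$ is a finite system of equations without constants, of total length $\ell$, and if $\Sigma(\bm{x},\bm{g})=1$ in $G$, then $\Sigma(\bm{z},r_k(\bm{g}))=1$ in $F(\bm{z})$ for all but at most $6\ell$ values of $k$.
\end{enumerate}
\end{co}

Several earlier ideas enter the proof of Theorem \ref{main}. On $F(a,b)$, the map $r$ is an instance of Rolli's syllable-by-syllable construction \cite{Rol09}, which also inspired the counterexamples of \cite{BC23} and \cite{Bac24}. To extend it to $G$, we use a variant of the separating cosets of Hull and Osin \cite[Section 3]{HO13}, who introduced them to extend quasi-cocycles with values in normed modules. A similar rigidity of projections appears in \cite{BBFS19}. Finally, Bestvina, Bromberg and Fujiwara \cite{BBF19} studied verbal width by means of infinitely many integer-valued quasimorphisms, only boundedly many of which fail to be additive on a given pair of elements. This is an abelian precursor of Theorem \ref{main}. Our contribution is the non-commutative statement, with an absolute constant, and its application to stability.

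\subsection*{An outline of the proof of Theorem \ref{th2}}

Every coset of $H=F(a,b)\times E$ carries a copy of the Cayley tree of $F(a,b)$, and $G$ projects equivariantly to each of these trees. To define $r(g)$, we list the cosets crossed by a geodesic from $1$ to $g$. In each of them, we read the long powers of $a$ that lie between the projections of $1$ and of $g$.

\smallskip

The three points $1$, $g$ and $gh$ span a tripod in each tree. The main difficulty is that the usual coarse estimates are not enough. Moving a projection by one edge may change the letter that is read, and this could happen in arbitrarily many cosets. We show that, in all but three of the relevant cosets, two of the three projections are \emph{equal}. These cosets cause no error, and the other three cause at most six errors in total.

\smallskip

The map $f$ is obtained from $r$ by sending finitely many generators $t_j$ to transpositions and the others to the identity. Each error then affects two points. On the other hand, given a permutation, we write down a test sequence that converges to $1$ in the profinite topology of $G$ and on which $f$ is eventually equal to that permutation.

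\tableofcontents

\section{Preliminaries}

\subsection{Conventions}

All cosets are left cosets, and paths in graphs are edge paths. For $v,w\in\FF$, let $D(v,w)$ be the least number of conjugates of letters whose product is $v^{-1}w$. This is a bi-invariant metric on $\FF$. In particular, if $w$ is obtained by erasing $m$ factors that are letters from a product representing $v$, then $D(v,w)\leq m$.

\smallskip

Three vertices $p_1,p_2,p_3$ of a tree span a \emph{tripod}. Its \emph{centre} is the unique vertex $m$ common to the three segments $[p_i,p_j]$, and its \emph{leg} at $p_i$ is the segment $[p_i,m]$. If $p_j=p_k$ with $j\neq k$, the legs at $p_j$ and $p_k$ have length zero.

\subsection{Hyperbolically embedded subgroups}\label{he}

Let $G$ be an acylindrically hyperbolic group. By \cite[Theorem 1.2]{Osi16} and \cite[Theorem 6.14]{DGO17}, there is a subgroup
\[H=F\times E,\qquad F=F(a,b),\quad E\text{ finite},\]
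that is hyperbolically embedded in $G$ with respect to some subset $X\subset G$. We fix these data for the rest of the paper, and denote the projection $H\rightarrow F$ by $h\mapsto\bar{h}$.

\smallskip

Let $\mathcal{C}$ be the Cayley graph of $G$ with respect to the disjoint union $X\sqcup(H\setminus\{1\})$. It is connected, and we denote its metric by $d$. An edge labelled by an element of $H\setminus\{1\}$ is called an \emph{$H$-edge}. Its two endpoints lie in the same coset $Y$ of $H$, and we call it an \emph{$H$-edge of $Y$}. Any two distinct points of $Y$ are joined by such an edge. Hence $Y$ has diameter $1$, and a geodesic of $\mathcal{C}$ contains at most one $H$-edge of $Y$.

\smallskip

By the definition of a hyperbolically embedded subgroup, $H$ carries a relative metric $\widehat{d}$ whose balls are finite. There is a constant $C$ such that every isolated $H$-component of a geodesic $k$-gon of $\mathcal{C}$ has $\widehat{d}$-length at most $Ck$ (see \cite[Lemma 2.4]{HO13}, which is deduced from \cite{DGO17}). We only need the following special case.

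\begin{lemme}\label{isolated}
There is an integer $R\geq 1$ with the following property. Consider a geodesic quadrilateral of $\mathcal{C}$, some of whose sides may be trivial. Suppose that one side is an $H$-edge of a coset $Y$, with label $h$, and that the other three sides contain no $H$-edge of $Y$. Then $\bar{h}$ has length at most $R$ in $F$.
\end{lemme}

\begin{proof}
The given side is an isolated $H$-component, so $\widehat{d}(1,h)\leq 4C$. Only finitely many elements $h$ satisfy this inequality.
\end{proof}

We fix such an integer $R$, and we set $\theta=6R$.

\section{Syllables and projections}

\subsection{Reading the syllables of a word}

For $e\in\mathbb{Z}$, define $\lambda(e)=t_{\abs{e}-\theta}^{\mathrm{sgn}(e)}$ if $\abs{e}>\theta$, and $\lambda(e)=1$ otherwise. Every $w\in F$ can be written uniquely as
\[w=b^{m_0}a^{e_1}b^{m_1}\cdots a^{e_s}b^{m_s},\]
where $e_1,\ldots,e_s$ and $m_1,\ldots,m_{s-1}$ are non-zero. We call the factors $a^{e_i}$ the \emph{syllables} of $w$, and we set
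\[\rho(w)=\lambda(e_1)\cdots\lambda(e_s)\in\FF.\]
One has $\rho(w^{-1})=\rho(w)^{-1}$, and $\rho(w)=1$ whenever $w$ has length at most $\theta$. If $p$ and $q$ are vertices of a labelled copy of the Cayley tree of $F$, we write $\rho(p,q)=\rho(w)$, where $w$ is the label of the segment from $p$ to $q$.

\begin{lemme}\label{tripod}
Let $p_1,p_2,p_3$ be vertices of the Cayley tree of $F$. There exist elements $\ell_i$ and $c_{ij}$ of $\FF$ such that
\[\rho(p_i,p_j)=\ell_i\,c_{ij}\,\ell_j^{-1}\qquad\text{for all }i\neq j,\]
each $c_{ij}$ is trivial or a letter, and $\ell_i=1$ if the leg at $p_i$ has length at most $\theta$.
\end{lemme}

\begin{proof}
Let $\Lambda$ be the line of $a$-edges through the centre of the tripod, and let $q_i$ be the vertex of $\Lambda$ closest to $p_i$. This vertex lies on the leg at $p_i$. Set $\ell_i=\rho(p_i,q_i)$ and $c_{ij}=\rho(q_i,q_j)$.

The segment $[p_i,p_j]$ is the concatenation of $[p_i,q_i]$, $[q_i,q_j]$ and $[q_j,p_j]$. The middle piece is labelled by a power of $a$, possibly trivial, so $c_{ij}$ is trivial or a letter. The edge of $[p_i,q_i]$ adjacent to $q_i$, if there is one, is not on $\Lambda$ and is therefore a $b$-edge. The same holds for $j$. Hence the subdivision does not cut any syllable, and the formula follows. The last assertion holds because $[p_i,q_i]$ is contained in the leg at $p_i$.
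\end{proof}

\subsection{Projections to the cosets of $H$}

Let $Y$ be a coset of $H$. Let $T_Y$ be the graph with vertex set $\{uE \ \vert \ u\in Y\}$, with an edge labelled $a$ from $uE$ to $uaE$ and an edge labelled $b$ from $uE$ to $ubE$. Since $E$ commutes with $F$, this graph is well defined and is a copy of the Cayley tree of $F$. The segment from $uE$ to $vE$ is labelled by $\overline{u^{-1}v}$. Left multiplication by $g\in G$ induces a label-preserving isomorphism $T_Y\rightarrow T_{gY}$.

\smallskip

For $x\in G$, let $N_Y(x)$ be the set of points of $Y$ that are closest to $x$ for the metric $d$.

\begin{lemme}\label{gate}
Let $x,y\in G$, and let $\gamma$ be a geodesic of $\mathcal{C}$ from $x$ to $y$.
\begin{enumerate}
\item If there exist $u\in N_Y(x)$ and $v\in N_Y(y)$ such that $uE$ and $vE$ are at distance greater than $R$ in $T_Y$, then $\gamma$ contains an $H$-edge of $Y$.
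\item If $\gamma$ contains an $H$-edge of $Y$, then this edge starts at distance $d(x,Y)$ from $x$, and $d(x,y)=d(x,Y)+1+d(Y,y)$.
\end{enumerate}
\end{lemme}

\begin{proof}
For (1), form a quadrilateral from a geodesic $[x,u]$, the $H$-edge from $u$ to $v$, a geodesic $[v,y]$ and $\gamma$. The sides $[x,u]$ and $[v,y]$ each have a single vertex in $Y$, so they contain no $H$-edge of $Y$. By Lemma \ref{isolated}, the side $\gamma$ must contain one.

For (2), let $u'$ and $v'$ be the initial and terminal vertices of the edge. Since $Y$ has diameter $1$, one has
\[d(x,u')+1+d(v',y)=d(x,y)\leq d(x,Y)+1+d(Y,y).\]
As $d(x,u')\geq d(x,Y)$ and $d(v',y)\geq d(Y,y)$, both of these inequalities are equalities.
\end{proof}

Applying (1) with $x=y$ shows that the image of $N_Y(x)$ in $T_Y$ has diameter at most $R$. It is therefore finite. Free groups are left-orderable, so we may fix a left-invariant total order on $F$. We order the vertices of $T_Y$ by declaring that $uE<vE$ if $1<\overline{u^{-1}v}$. The isomorphisms $T_Y\rightarrow T_{gY}$ preserve these orders.

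\begin{de}
The \emph{projection} $\pi_Y(x)$ of $x\in G$ to $T_Y$ is the smallest vertex in the image of $N_Y(x)$. For $x,y\in G$, we denote by $d_Y(x,y)$ the distance between $\pi_Y(x)$ and $\pi_Y(y)$ in $T_Y$.
\end{de}

Note that $\pi_{gY}(gx)=g\pi_Y(x)$, that $\pi_Y(u)=uE$ for $u\in Y$, and that $d_Y$ satisfies the triangle inequality.

\begin{lemme}\label{axioms}
Let $Y$ and $Y'$ be distinct cosets of $H$, and let $x,y,z\in G$.
\begin{enumerate}
\item If $d_Y(x,y)>R$, then every geodesic from $x$ to $y$ contains an $H$-edge of $Y$.
\item For all $u,u'\in Y'$, one has $d_Y(u,u')\leq R$.
\item If $d_Y(u,y)>R$ and $d_Y(u,z)>R$ for every $u\in Y'$, then $\pi_{Y'}(y)=\pi_{Y'}(z)$.
\end{enumerate}
\end{lemme}

\begin{proof}
The first assertion is a special case of Lemma \ref{gate}(1). It implies the second, because two distinct points of $Y'$ are joined by a geodesic consisting of a single $H$-edge of $Y'$.

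For the third, the first assertion and Lemma \ref{gate}(2) give
\[d(u,y)=d(u,Y)+1+d(Y,y)\qquad\text{for every }u\in Y'.\]
Hence $N_{Y'}(y)$ is the set of points $u\in Y'$ that minimise $d(u,Y)$. The same is true of $N_{Y'}(z)$. These two sets are thus equal, and so are the projections.
\end{proof}

For $x,y\in G$, let $\mathcal{S}(x,y)$ be the set of cosets $Y$ such that $d_Y(x,y)>R$. By Lemma \ref{axioms}(1), every geodesic from $x$ to $y$ contains an $H$-edge of each of these cosets, so $\mathcal{S}(x,y)$ is finite. We order it by the positions of these edges along the geodesic. By Lemma \ref{gate}(2), this is the order by increasing distance from $x$, so it does not depend on the geodesic. The set $\mathcal{S}(y,x)$ is the same set with the opposite order.

\smallskip

The next proposition provides the exact equalities announced in the introduction.

\begin{prop}\label{exact}
Let $x,y,z\in G$, and let $Y$ be a coset such that $d_Y(x,y)>3R$ and $d_Y(x,z)>3R$. If $Y'$ strictly precedes $Y$ in $\mathcal{S}(x,y)$, then $\pi_{Y'}(y)=\pi_{Y'}(z)$.
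\end{prop}

\begin{proof}
Choose a geodesic from $x$ to $y$, and let $u_0$ be the initial vertex of its $H$-edge of $Y'$. The part of this geodesic between $x$ and $u_0$ contains no $H$-edge of $Y$. Hence $d_Y(x,u_0)\leq R$ by Lemma \ref{axioms}(1). By Lemma \ref{axioms}(2), it follows that $d_Y(x,u)\leq 2R$ for every $u\in Y'$. The triangle inequality then gives $d_Y(u,y)>R$ and $d_Y(u,z)>R$ for every $u\in Y'$, and Lemma \ref{axioms}(3) applies.
\end{proof}

\section{Proof of the uniform version of Merzlyakov's theorem}

\subsection{Proof of Theorem \ref{main}}

For $x,y\in G$, define
\[r(x,y)=\prod_{Y\in\mathcal{S}(x,y)}\rho(\pi_Y(x),\pi_Y(y))\in\FF,\]
the product being taken in the order of $\mathcal{S}(x,y)$. By construction, $r(y,x)=r(x,y)^{-1}$, and $r(gx,gy)=r(x,y)$ for every $g\in G$.

\begin{prop}\label{triangle}
For all $x_1,x_2,x_3\in G$, one has $D\big(r(x_1,x_2)\,r(x_2,x_3),\ r(x_1,x_3)\big)\leq 6$.
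\end{prop}

\begin{proof}
Throughout the proof, $\{i,j,k\}=\{1,2,3\}$. For each coset $Y$, consider the tripod of $T_Y$ spanned by $\pi_Y(x_1)$, $\pi_Y(x_2)$ and $\pi_Y(x_3)$. Let $\mathcal{L}_i$ be the set of cosets for which the leg at $\pi_Y(x_i)$ has length greater than $3R$.

If $Y\in\mathcal{L}_i$, then $d_Y(x_i,x_j)>3R$ and $d_Y(x_i,x_k)>3R$. Thus $\mathcal{L}_i$ is contained in both $\mathcal{S}(x_i,x_j)$ and $\mathcal{S}(x_i,x_k)$. These two sets induce the same order on $\mathcal{L}_i$, namely the order by increasing distance from $x_i$. If $\mathcal{L}_i$ is non-empty, we denote its last element by $Y_i$. The cosets $Y_i$, of which there are at most three, are called \emph{exceptional}.

\smallskip

\textbf{Step 1: the position of the cosets.} Let $Y\in\mathcal{L}_i$, and let $Y'$ strictly precede $Y$ in $\mathcal{S}(x_i,x_j)$. By Proposition \ref{exact}, one has $\pi_{Y'}(x_j)=\pi_{Y'}(x_k)$. The legs at these two points have length zero, so $Y'$ belongs to neither $\mathcal{L}_j$ nor $\mathcal{L}_k$. This has two consequences.
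\begin{itemize}
\item[(a)] In $\mathcal{S}(x_i,x_j)$, no element of $\mathcal{L}_j$ strictly precedes an element of $\mathcal{L}_i$.
\item[(b)] If $Y\in\mathcal{L}_i$ and $Y\neq Y_i$, then $\pi_Y(x_j)=\pi_Y(x_k)$ and $Y\notin\mathcal{L}_j\cup\mathcal{L}_k$.
\end{itemize}

\smallskip

\textbf{Step 2: the contribution of one coset.} For every $Y\in\mathcal{L}_1\cup\mathcal{L}_2\cup\mathcal{L}_3$, we choose elements $\ell_i(Y)$ and $c_{ij}(Y)$ such that
\[\rho(\pi_Y(x_i),\pi_Y(x_j))=\ell_i(Y)\,c_{ij}(Y)\,\ell_j(Y)^{-1}\qquad\text{for all }i\neq j.\]
If $Y$ is exceptional, we take the elements given by Lemma \ref{tripod}. Otherwise, by (b), the coset $Y$ lies in exactly one set $\mathcal{L}_i$, and $\pi_Y(x_j)=\pi_Y(x_k)$. In this case we take $\ell_i(Y)=\rho(\pi_Y(x_i),\pi_Y(x_j))$, and we take all the other elements to be trivial.

In both cases, $\ell_i(Y)=1$ unless $Y\in\mathcal{L}_i$. Moreover, each $c_{ij}(Y)$ is trivial or a letter, and it is trivial unless $Y$ is exceptional.

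\smallskip

\textbf{Step 3: the contribution of one side.} If $Y\notin\mathcal{L}_i\cup\mathcal{L}_j$, then $d_Y(x_i,x_j)\leq 6R=\theta$, so $\rho(\pi_Y(x_i),\pi_Y(x_j))=1$. Therefore
\[r(x_i,x_j)=\prod_{Y\in\mathcal{L}_i\cup\mathcal{L}_j}\ell_i(Y)\,c_{ij}(Y)\,\ell_j(Y)^{-1},\]
in the order of $\mathcal{S}(x_i,x_j)$. Set $A_i=\prod_{Y\in\mathcal{L}_i}\ell_i(Y)$, in the order of $\mathcal{L}_i$.

Erase the factors $c_{ij}(Y)$ from the product above. By (a), the factors $\ell_i(Y)$ with $Y\in\mathcal{L}_i$ all come before the factors $\ell_j(Y)^{-1}$ with $Y\in\mathcal{L}_j$, and the latter appear in the reverse of the order of $\mathcal{L}_j$. The remaining factors are trivial. The result is thus $A_iA_j^{-1}$, and
\[D\big(r(x_i,x_j),\,A_iA_j^{-1}\big)\leq n_{ij},\]
where $n_{ij}$ is the number of exceptional cosets in $\mathcal{L}_i\cup\mathcal{L}_j$.

\smallskip

\textbf{Step 4: counting the errors.} One has $(A_1A_2^{-1})(A_2A_3^{-1})=A_1A_3^{-1}$. Since $D$ is bi-invariant, the distance in the statement is at most $n_{12}+n_{23}+n_{13}$. If there are at most two exceptional cosets, each $n_{ij}$ is at most $2$. Suppose that there are three. If $Y_k$ belonged to $\mathcal{L}_i$, then (b) would give $Y_k\notin\mathcal{L}_k$, because $Y_k\neq Y_i$. This is absurd. In the same way $Y_k\notin\mathcal{L}_j$, so each $n_{ij}$ is again at most $2$.
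\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Define $r(g)=r(1,g)$. Then $r(g^{-1})=r(g,1)=r(g)^{-1}$ and $r(h)=r(g,gh)$. Property (1) follows from Proposition \ref{triangle}, applied to the points $1$, $g$ and $gh$.

Let $w\in F$. Both $1$ and $w$ lie in $H$, so Lemma \ref{axioms}(2) shows that $\mathcal{S}(1,w)$ contains no coset other than $H$. If $w$ has length greater than $R$, it follows that $r(w)=\rho(E,wE)=\rho(w)$. Otherwise $r(w)$ and $\rho(w)$ are both trivial. Hence $r$ coincides with $\rho$ on $F$, which gives property (2).
\end{proof}

\subsection{Proof of Corollary \ref{merz}}

We use the test words of \cite[Section 6.1]{AF22}, with shifted exponents and with a power of $b$ added at both ends. For $1\leq i\leq p$, set
\[x_i=b^{i}\,a^{\theta+(i-1)K+1}\,b\,a^{\theta+(i-1)K+2}\,b\cdots b\,a^{\theta+iK}\,b^{i}.\]
In a reduced word in $x_1,\ldots,x_p$, two consecutive factors are separated by a non-trivial power of $b$. By Theorem \ref{main}(2), the restriction of $r$ to $\langle\bm{x}\rangle$ is therefore the homomorphism that sends $x_i$ to $t_{(i-1)K+1}\cdots t_{iK}$.

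\smallskip

Let $\varphi_k:\FF\rightarrow F(\bm{z})$ be the homomorphism that sends $t_{(i-1)K+k}$ to $z_i$ for $1\leq i\leq p$ and kills the other generators. Set $r_k=\varphi_k\circ r$. Property (1) is then clear. Each letter is killed by all but at most one of the $\varphi_k$, so property (2) follows from Theorem \ref{main}(1).

\smallskip

Finally, $r_k$ commutes with inversion and sends $1$ to $1$. If $g_1\cdots g_m=1$ in $G$, then $m-1$ applications of (2) give $r_k(g_1)\cdots r_k(g_m)=1$ for all but at most $6(m-1)$ values of $k$. Applying this to each equation of $\Sigma$, and using $r_k(\bm{x})=\bm{z}$, we obtain (3).\qed

\section{Test sequences and instability}

\subsection{Construction of a test sequence}

The following proposition gives both the almost-homomorphisms and the elements that keep them away from true homomorphisms.

\begin{prop}\label{test}
Let $Q$ be a group and let $s_1,\ldots,s_J\in Q$. There exists a map $f:G\rightarrow Q$ with the following two properties.
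\begin{enumerate}
\item For all $g,h\in G$, the element $f(gh)^{-1}f(g)f(h)$ is a product of at most six conjugates of elements $s_j^{\pm 1}$.
\item Let $q=s_{j_1}\cdots s_{j_m}$, and for $M\in\mathbb{Z}$ set
\[w_M=\prod_{i=1}^{m}a^{\theta+j_i}\,b^{M}\,a^{M-\theta-j_i}\,b^{M}.\]
Then $f(w_M)=q$ for every $M>2\theta+2J$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\varphi:\FF\rightarrow Q$ be the homomorphism that sends $t_j$ to $s_j$ for $j\leq J$ and to $1$ for $j>J$. Set $f=\varphi\circ r$. Property (1) follows from Theorem \ref{main}(1). If $M>2\theta+2J$, then $M-2\theta-j_i>J$ for all $i$, and Theorem \ref{main}(2) gives
\[r(w_M)=\prod_{i=1}^m t_{j_i}\,t_{M-2\theta-j_i}.\]
The image of this element under $\varphi$ is $q$.
\end{proof}

\begin{rque}\label{collapse}
The word $w_M$ becomes trivial if one erases its $m$ factors $a^M$ and its $2m$ factors $b^M$. In particular, $w_0=1$, and $w_M$ is killed by every homomorphism that kills $a^M$ and $b^M$.
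\end{rque}

\subsection{Permutations}

\begin{proof}[Proof of Theorems \ref{th1} and \ref{th2}]
Apply Proposition \ref{test} with $Q=\Sym(n)$, taking for $s_1,\ldots,s_J$ the list of all transpositions. A product of at most six transpositions moves at most $12$ points, which proves (1).

Let $G_0$ be a finite-index subgroup of $G$, and let $G_1\subset G_0$ be a normal subgroup of finite index in $G$. Let $q\in\Sym(n)$. Write $q$ as a product of transpositions, and let $(w_M)$ be the corresponding sequence. Choose $M>2\theta+2J$ divisible by $[G:G_1]$. Then $f(w_M)=q$, and $w_M\in G_1$ by Remark \ref{collapse}. This proves (2).

Now let $\psi:G\rightarrow\Sym(N)$ be a homomorphism with $N\geq n$. By (2), there is $g\in\ker\psi$ such that $f(g)$ is an $n$-cycle. Then
\[d_H(f(g),\psi(g))=\frac{n+(N-n)}{N}=1.\]
This completes the proof of Theorem \ref{th2}. Letting $n$ tend to infinity gives Theorem \ref{th1}.
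\end{proof}

\begin{proof}[Proof of Corollary \ref{virtual}]
Let $\Gamma_0\subset\Gamma$ be a subgroup of finite index $m$ that maps onto an acylindrically hyperbolic group. Composing this epimorphism with the map of Theorem \ref{th2}, we get a map $f_0:\Gamma_0\rightarrow\Sym(n)$ of defect at most $12/n$ that sends every finite-index subgroup onto $\Sym(n)$.

Choose coset representatives $\gamma_1=1,\gamma_2,\ldots,\gamma_m$ of $\Gamma_0$ in $\Gamma$. For $\gamma\in\Gamma$, write $\gamma\gamma_i=\gamma_{\gamma\cdot i}\,\beta(\gamma,i)$ with $\beta(\gamma,i)\in\Gamma_0$. Define a permutation $f(\gamma)$ of $\{1,\ldots,m\}\times\{1,\ldots,n\}$ by
\[f(\gamma)(i,x)=\big(\gamma\cdot i,\ f_0(\beta(\gamma,i))(x)\big).\]
Since $\beta(\gamma\gamma',i)=\beta(\gamma,\gamma'\cdot i)\beta(\gamma',i)$, the map $f:\Gamma\rightarrow\Sym(mn)$ has defect at most $12/n$.

Let $\psi:\Gamma\rightarrow\Sym(N)$ be a homomorphism with $N\geq mn$. There is $\gamma\in\Gamma_0\cap\ker\psi$ such that $f_0(\gamma)$ is an $n$-cycle. Then $f(\gamma)$ moves the $n$ points $(1,x)$, so
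\[d_\infty(f,\psi)\geq\frac{n+N-mn}{N}\geq\frac{1}{m}.\]
As $n$ is arbitrary, $\Gamma$ is not uniformly flexibly stable.

\smallskip

For the second assertion, recall that amenable groups are uniformly flexibly stable \cite[Theorem 1.2]{BC23}. A non-amenable group in any of the three families satisfies the hypothesis of the first assertion, by the following known results. A subgroup of a hyperbolic group is virtually cyclic or acylindrically hyperbolic \cite[Theorem 1.1]{Osi16}. A subgroup of the mapping class group is virtually abelian, or has a finite-index subgroup with an acylindrically hyperbolic quotient \cite[Theorem 2.21]{DGO17}. A subgroup of the fundamental group of a compact $3$-manifold is virtually polycyclic, or has an acylindrically hyperbolic quotient \cite[Theorem 2.8]{MO15}.
\end{proof}

\subsection{Compact groups}

\begin{proof}[Proof of Theorem \ref{compact}]
We denote the metric of $Q\in\mathcal{Q}$ by $d_Q$. Since it is bi-invariant, its balls around $1$ are symmetric and the subgroups $Q_\varepsilon$ are normal.

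Suppose first that $\mathcal{Q}$ is non-archimedean. Let $f$ be a map of defect at most $\delta$ from a free group to $Q\in\mathcal{Q}$, and let $\psi$ be the homomorphism that agrees with $f$ on a basis. The map $f$ induces a homomorphism to $Q/Q_\delta$, which must be the one induced by $\psi$. So $f$ and $\psi$ are at distance at most $\mathrm{diam}(Q_\delta)$, and stability follows.

Suppose now that $\mathcal{Q}$ is not non-archimedean. Then there is $c>0$ such that, for every $\varepsilon>0$, some $Q\in\mathcal{Q}$ contains an element $q=s_1\cdots s_J$ with $d_Q(1,q)\geq c$ and $d_Q(1,s_j)\leq\varepsilon$ for all $j$. Let $f$ and $(w_M)$ be given by Proposition \ref{test} for this product. The defect of $f$ is at most $6\varepsilon$.

Let $\psi:G\rightarrow Q$ be a homomorphism, and let $\eta>0$. Since $Q\times Q$ is a compact group, there are arbitrarily large integers $M$ such that $\psi(a)^M$ and $\psi(b)^M$ both lie within $\eta$ of $1$. For such $M$, Remark \ref{collapse} and bi-invariance give $d_Q(1,\psi(w_M))\leq 3J\eta$, whereas $f(w_M)=q$ if $M$ is large. As $\eta$ is arbitrary, $f$ is at distance at least $c$ from $\psi$.
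\end{proof}

\subsection{The rank metric}

Here recurrence in a compact group is replaced with a standard fact about linear recurrences. Call a function $\mathbb{Z}\rightarrow\Bbbk$ \emph{recurrent} if its translates span a finite-dimensional vector space. Recurrent functions form a $\Bbbk$-algebra. For every invertible matrix $A$, this algebra contains the entries of $M\mapsto A^M$.

\begin{lemme}\label{recurrent}
A recurrent function that vanishes at all sufficiently large integers is identically zero.
\end{lemme}

\begin{proof}
Let $V$ be the span of its translates, and let $V_m\subset V$ consist of the functions that vanish on $[m,\infty)$. One has $V_m\subset V_{m+1}$, and translation by $1$ is an isomorphism between these two spaces. They are finite-dimensional, hence equal. So a function that belongs to one of the $V_m$ belongs to all of them, and is zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{rank}]
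Let $q$ be the companion matrix of the polynomial $T^n-T+1$. This polynomial takes the value $1$ at $0$ and at $1$, so $q$ is invertible and $\det(I_n-q)=1$. By Gaussian elimination, $q=s_1\cdots s_J$ for some invertible matrices $s_j$ with $\rk(s_j-I_n)\leq 1$. Let $f$ and $(w_M)$ be given by Proposition \ref{test} for this product. The function $s\mapsto\rk(s-I_n)$ is subadditive on $\GL_n(\Bbbk)$, and invariant under conjugation and inversion. This gives (1).

Let $\psi:G\rightarrow\GL_N(\Bbbk)$ be a homomorphism with $N\geq n$, and set
\[\Delta(M)=\det(\psi(w_M)-\widehat{q}\,).\]
This is a polynomial in the entries of $\psi(a)^M$ and $\psi(b)^M$, so $\Delta$ is recurrent. Since $w_0=1$, one has $\Delta(0)=\det(I_N-\widehat{q}\,)=1$. By Lemma \ref{recurrent}, there is $M>2\theta+2J$ such that $\Delta(M)\neq 0$. As $f(w_M)=q$, the element $g=w_M$ satisfies (2).
\end{proof}

\section{Questions and comments}

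The quasimorphisms of a non-elementary hyperbolic group form a space of infinite dimension \cite{EF97}. Theorem \ref{main} gives a counterpart of this fact for permutations.

\begin{prop}
Let $G$ be an acylindrically hyperbolic group and let $n\geq 2$. There are continuum many maps $G\rightarrow\Sym(n)$ of defect at most $12/n$ that are pairwise at distance $1$.
\end{prop}

\begin{proof}
Take a family of continuum many infinite sets of positive integers with pairwise finite intersections. For a set $A$ in this family, let $\varphi_A:\FF\rightarrow\Sym(n)$ kill $t_j$ for $j\notin A$ and send $t_j$ to a transposition for $j\in A$, in such a way that each transposition occurs infinitely often. The map $f_A=\varphi_A\circ r$ has defect at most $12/n$. If $B\neq A$ is another set in the family, choose $j_1,\ldots,j_m\in A\setminus B$ such that $\varphi_A(t_{j_1}\cdots t_{j_m})$ is an $n$-cycle. On the element $a^{\theta+j_1}b\cdots a^{\theta+j_m}b$, the map $f_A$ takes this $n$-cycle as its value, while $f_B$ takes the value $1$.
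\end{proof}

Bestvina and Fujiwara \cite{BF02} constructed quasimorphisms under a hypothesis much weaker than acylindricity. They only require an action on a hyperbolic space with two independent loxodromic elements that are inequivalent in their sense. Our argument does not cover this case, since it relies on the exact equalities of Proposition \ref{exact}.

\begin{qu}
Does every group satisfying the condition of Bestvina and Fujiwara fail to be uniformly flexibly stable?
\end{qu}

All the unstable groups produced here contain non-abelian free subgroups. Free Burnside groups are limits of hyperbolic groups, but we do not know how to keep the number of errors in Proposition \ref{triangle} bounded along such a limit.

\begin{qu}
Is a non-cyclic free Burnside group of large odd exponent uniformly flexibly stable?
\end{qu}

\end{document}
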